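\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Rem}[Def]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\reg}{\mathrm{reg}}
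\newcommand{\db}{\bar\partial}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Irr}{Irr}

\begin{document}

\title[Purity of coherent IC-sheaves and canonical bases]
{Purity of coherent IC-sheaves on affine Grassmannians and canonical bases of Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any connected complex reductive group and $N$ a representation of $G$. We give a characterization of Kazhdan--Lusztig type for the classes of simple Koszul-perverse sheaves in the quantized $K$-theoretic Coulomb branch of $(G,N)$. For $N=0$ these are the classes of coherent IC-sheaves on the affine Grassmannian, which Finkelberg and Fujita determined for $G=GL_n$. The proof rests on a purity theorem for coherent IC-sheaves, obtained by $L^2$ methods on the hyperk\"ahler transversal slices.
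\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $G$ be a connected complex reductive group and $\Gr=G(\Kk)/G(\Oo)$ its affine Grassmannian, with $\Kk=\C(\!(t)\!)$ and $\Oo=\C[\![t]\!]$. The simple equivariant perverse coherent sheaves on $\Gr$ give a basis of the ring $K^{G(\Oo)\rtimes\C^\times}(\Gr)$, see \cite{BFM05}. More generally, let $\Aa$ be the quantized $K$-theoretic Coulomb branch attached to a representation $N$ of $G$ \cite{BFN18}. Cautis and Williams \cite{CW23} constructed a basis of $\Aa$ from simple Koszul-perverse sheaves. These sheaves are produced by cohomological truncations, which do not descend to $K$-theory. So it is not clear from the definition which elements of $\Aa$ one obtains.

For $G=GL_n$ and $N=0$, Finkelberg and Fujita \cite{FF21} proved that one obtains the dual canonical basis of a quantum unipotent cell. They used the cluster structure of \cite{CW19} and Bezrukavnikov's positivity theorem for the nilpotent cone \cite{Bez06}, and they asked for an algebraic characterization of the basis for other groups. Recently Cautis and Vasserot \cite{CV26} extended the comparison with dual canonical bases to unframed simply laced quivers of finite type with strictly dominant dimension vector. They asked for a characterization in $K$-theory beyond that case. Dumanski and Krylov \cite{DK26} treated resolutions of Schubert varieties for $GL_n$. In all these results $G$ is a product of general linear groups. On the physical side, Gaiotto \cite{Gai26} has proposed an axiomatic description of canonical bases of Coulomb branches, involving bar invariance and an $O(q)$ condition. The shape of the answer below is anticipated there.

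We solve the problem for all $G$ and $N$. Fixed point localization attaches to $\xi\in\Aa$ a rational function $c_\mu(\xi)$ for each dominant coweight $\mu$. The simple objects $\Pp_{\lambda,M}$ are labeled by a dominant coweight $\lambda$ and an irreducible representation $M$ of its centralizer. We prove (Theorem~\ref{Thm:main}) that $[\Pp_{\lambda,M}]$ is the only element of $\Aa$ such that
\[
c_\lambda=\ch M,\qquad c_\mu|_{q=0}=c_\mu|_{q=\infty}=0\quad(\mu\ne\lambda).
\]
This gives a finite algorithm for the basis. It is equivalent to a characterization by bar invariance and a condition modulo $q^{-1}$ (Corollary~\ref{Cor:bar}). For $N=0$ we also prove that $\Ext^i$ between simple objects lives in degrees $\le -i$ (Theorem~\ref{Thm:Ext}), so that the basis is almost orthonormal for the Euler form.

These statements follow from a coherent analogue of Gabber's purity theorem (Theorem~\ref{Thm:purity}). Its proof uses no constructible sheaves. A transversal slice in $\Gr$ is a space of circle-invariant instantons \cite{Kro85,BF10}, hence a singular hyperk\"ahler cone. We show that the logarithm of the ADHM determinant is the potential of a complete quaternionic Hermitian metric, which has logarithmic type on an iterated weighted blow-up of the slice. A Bochner estimate for this metric shows that cohomological truncation agrees with truncation by degree.

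Several ideas are borrowed. The Kodaira identities for such metrics, and their use for vanishing above half the dimension, are due to Verbitsky \cite{Ver02,Ver07}. Vanishing theorems of the same shape on smooth compact twistor spaces were proved by Nagatomo and Nitta \cite{NN97}. The use of a potential with bounded gradient goes back to Donnelly and Fefferman \cite{DF83}. The comparison of the two truncations is modeled on weighted cohomology \cite{GHM94,Mor08}.

We prove the bound on $\Ext$ groups only for $N=0$. We do not construct cluster structures, or compare our bases with those of quantum groups in new cases.

\subsection{Overall convention}
Varieties are complex algebraic. For an algebraic group $H$ we write $\Irr H$ for the set of irreducible representations, and $D^H_{coh}(X)$ for the bounded equivariant coherent derived category. Hermitian adjoints are denoted by $\dagger$, and norms of matrices are Hilbert--Schmidt norms. For positive functions or Hermitian forms, $A\lesssim B$ means $A\le CB$ for a constant $C$, and $A\asymp B$ means $A\lesssim B\lesssim A$.

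\section{Perverse coherent sheaves and Coulomb branches}

\subsection{Affine Grassmannian and transversal slices}
We use the normalizations of \cite{FF21}. Put $\widehat G=G(\Oo)\rtimes\C^\times$, where $a\in\C^\times$ acts by $\gamma(t)\mapsto\gamma(a^4t)$. The tautological character of $\C^\times$ is $q^{1/2}$, and the exponent of $q$ is called the \emph{degree}. Fix a maximal torus $T\subset G$ and positive roots. The letters $\lambda,\mu,\nu$ denote dominant coweights.

Let $\Gr^\mu$ be the orbit of $[t^\mu]$, let $d_\mu$ be its dimension, and let $L_\mu\subset G$ be the centralizer of $\mu$. Put $h_\mu(a)=(a^{-2\mu},a)\in\widehat G$. Then $L_\mu\times h_\mu(\C^\times)$ is a Levi subgroup of the stabilizer of $[t^\mu]$. When we work at $[t^\mu]$, degrees are taken with respect to $h_\mu$. Thus $\mathfrak g_\alpha t^k$ has degree $2k-\langle\alpha,\mu\rangle$, and the Lie algebra $\mathfrak u_\mu$ of the unipotent radical of the stabilizer lives in degrees $\ge1$.

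Fix $\lambda$ and let $G_1=\ker(G[t^{-1}]\to G)$. For $\mu\le\lambda$ put
\[
\mathcal W_\mu=G_1t^\mu\cap t^\mu G_1,\qquad
X_\mu=\mathcal W_\mu\cap\overline{G(\Oo)t^\lambda G(\Oo)},\qquad 2n_\mu=d_\lambda-d_\mu .
\]
The following facts are standard, see e.g.\ \cite{BF10}. The slice $X_\mu$ is a normal affine variety of dimension $2n_\mu$. With $U_\mu=G[t]\cap t^\mu G_1t^{-\mu}$, the action map $U_\mu\times X_\mu\to\overline{\Gr}{}^\lambda$ is an open embedding. The strata $S_\nu=X_\mu\cap\Gr^\nu$, $\mu\le\nu\le\lambda$, are smooth of codimension $2n_\nu$. We write $X^\reg_\mu=S_\lambda$, $\{o\}=S_\mu$ and $X_\mu^\circ=X_\mu\setminus\{o\}$. The ring $\C[X_\mu]$ is positively graded by $h_\mu$. We denote by $x\mapsto a\cdot x$ the contracting action for which functions of degree $k$ are homogeneous of degree $k$.

\begin{Def}
A \emph{chart of type $\nu$} on $X_\mu$ is a variety $\Gamma$ with an \'etale map $e\colon\Gamma\to X_\mu$, a smooth map $p\colon\Gamma\to X_\nu$, and maps $k_1,k_2\colon\Gamma\to G[t]$ such that $e=k_1pk_2$.
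\end{Def}

Every point of $S_\nu$ lies in $e(p^{-1}(o))$ for some chart. Indeed, write the point as $k[t^\nu]$ with $k\in G[t]$, and take for $\Gamma$ a small neighborhood of it in $X_\mu\cap kU_\nu X_\nu$. The projection $p$ is smooth because $X_\mu$ is transversal to the orbits. Charts can be composed by taking fiber products.

\subsection{Perverse coherent sheaves}
We use the middle perverse $t$-structure \cite{AB10} on $D^{\widehat G}_{coh}(\Gr)$. Complexes on the component of $\Gr^\lambda$ are formally placed in cohomological degrees $d_\lambda/2+\Z$. For an equivariant vector bundle $\Vv$ on $\Gr^\lambda$, let $\IC(\Vv)$ be the minimal extension of $q^{d_\lambda/2}\Vv[d_\lambda/2]$.

Let $\mathcal T$ be the equivariant $L_\lambda$-torsor on $\Gr^\lambda$ for which $h_\lambda$ and the unipotent radical act trivially on the fiber at $[t^\lambda]$, and $L_\lambda$ acts tautologically. A representation $M$ of $L_\lambda$ gives a bundle $\Vv_M$. Up to powers of $q^{1/2}$, the simple perverse coherent sheaves are the $\IC(\Vv_M)$ with $M\in\Irr L_\lambda$.

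\begin{Def}\label{Def:IC}
Let $\Vv$ be a $\C^\times$-equivariant vector bundle on $X_\mu^\reg$. An extension $F\in D^{\C^\times}_{coh}(X_\mu)$ of $\Vv$ is an \emph{IC-extension} if, for all $\mu\le\nu<\lambda$,
\[
\Hh^j(F)=0\text{ along }S_\nu\quad(j\ge n_\nu),\qquad \Hh^j_{S_\nu}(F)=0\quad(j\le n_\nu).
\]
\end{Def}

An IC-extension is unique: it is obtained from $\Vv$ by adding the strata in order of decreasing dimension, each time applying the derived direct image and $\tau_{<n_\nu}$. By \cite[Theorem 4.2]{AB10}, for an equivariant bundle $\Vv$ on $\Gr^\lambda$ we have
\begin{equation}\label{Eq:restriction}
\IC(\Vv)|_{X_\mu}=q^{d_\lambda/2}F[d_\lambda/2],
\end{equation}
where $F$ is the IC-extension of $\Vv|_{X^\reg_\mu}$.

\subsection{Koszul-perverse sheaves}
Let $\mathcal R$ be the derived space of triples of $(G,N)$. It has an action of $\widehat G\times\C^\times$, where the last factor scales $N$ by a character $\eta$. Let $\mathsf i\colon\mathcal R\to\Gr\times N(\Oo)$ be the natural embedding and $\mathsf s\colon\Gr\to\Gr\times N(\Oo)$ the zero section. Put $\Phi=\mathsf s^*\mathsf i_*$, and decompose it under the scaling action as $\Phi\Ff=\bigoplus_b\eta^{-b}\Phi_b(\Ff)[b]$. We use the following results of \cite{CW23}.
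\begin{enumerate}
\item There is a bounded $t$-structure on $D^{\widehat G\times\C^\times}_{coh}(\mathcal R)$ with heart of finite length, for which all $\Phi_b$ are $t$-exact. An object $\Ff$ is in the heart if and only if all $\Phi_b\Ff$ are perverse.
\item Up to shifts and twists, the simple objects are the $\Pp_{\lambda,M}$ with $M\in\Irr L_\lambda$. Here $\Pp_{\lambda,M}$ is supported over $\overline{\Gr}{}^\lambda$. Over $\Gr^\lambda$ it is the pull-back of $q^{d_\lambda/2}\Vv_M[d_\lambda/2]$ to the classical locus of $\mathcal R$, which is the vector bundle with fibers $N(\Oo)\cap\gamma N(\Oo)$.
\item Every object is a flat pull-back from a finite-dimensional approximation, which is the derived intersection of two subbundles of a vector bundle of finite rank over a closed invariant subscheme of $\Gr$. Statement (1) holds there, compatibly with pull-back.
\end{enumerate}
Put $\Aa=K^{\widehat G\times\C^\times}(\mathcal R)$ and $y=q\eta^{-1}$. The classes $[\Pp_{\lambda,M}]$ form a basis of $\Aa$ over $\Z[q^{\pm1/2},y^{\pm1}]$. For $N=0$ we forget the scaling action, so that $\Aa=K^{\widehat G}(\Gr)$ and $\Pp_{\lambda,M}=\IC(\Vv_M)$.

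Let $\Qq$ be the bundle on $\Gr^\lambda$ with fibers $N(\Oo)/(N(\Oo)\cap\gamma N(\Oo))$, taken without its scaling weight.

\begin{Lem}\label{Lem:KP}
We have $\Phi_b(\Pp_{\lambda,M})\cong\IC(\Vv_M\otimes\Lambda^b\Qq^*)$.
\end{Lem}
\begin{proof}
Over $\Gr^\lambda$ this follows from the Koszul resolution. It remains to show that $\Phi\Pp_{\lambda,M}$ has no quotient or subobject supported on the boundary of $\Gr^\lambda$. We work on a finite-dimensional approximation, where $\mathsf i$ and $\mathsf s$ are quasi-smooth closed embeddings. There $\Phi$ has a right adjoint $\Phi^R$ and a left adjoint, and both preserve coherence and supports in $\Gr$.

A nonzero map from $\Phi\Pp_{\lambda,M}$ to an object $\mathcal S$ of the heart supported on the boundary gives a nonzero map $\Pp_{\lambda,M}\to H^0(\Phi^R\mathcal S)$, since $\Phi^R$ is left $t$-exact. This is impossible, because the source is simple and the target is supported over the boundary. Subobjects are excluded in the same way by the left adjoint.
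\end{proof}

\subsection{Local characters}
For $F\in D^{L_\mu\times\C^\times}_{coh}(X_\mu)$, the series $\chi(F)=\sum_j(-1)^j\ch H^j(X_\mu,F)$ is the expansion at $q=0$ of a rational function. The expansion of that function at $q=\infty$ is $\sum_j(-1)^j\ch H^j_o(X_\mu,F)$, where $H_o$ is local cohomology. Both facts follow from a finite free resolution over a polynomial ring. Put
\[
\mathsf e_\mu=\prod_{\beta}\prod_{0\le k<\langle\beta,\mu\rangle}\bigl(1-ye^{-\beta}q^{\langle\beta,\mu\rangle-1-2k}\bigr),
\]
where $\beta$ runs over the weights of $N$ with multiplicity.

\begin{Def}
The \emph{local character} of $\xi\in\Aa$ at $\mu$ is
\[
c_\mu(\xi)=q^{-d_\mu/2}\,\mathsf e_\mu^{-1}\,\chi\bigl((\Phi\xi)|_{X_\mu}[-d_\mu/2]\bigr).
\]
Here only the component of $\Gr^\mu$ is used, and $\lambda$ is taken large enough. We regard $c_\mu(\xi)$ as a rational function of $q^{1/2}$ whose coefficients are rational functions on $T\times\C^\times_y$.
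\end{Def}

These functions are elementary. Write $\Phi\xi=\sum_\theta f_\theta[t^\theta]$ by fixed point localization, where $\theta$ runs over all coweights; this is the usual realization of $\Aa$ by difference operators. The open embedding of $U_\mu\times X_\mu$ gives
\[
c_\mu(\xi)=\pm q^{-d_\mu/2}\,\mathsf e_\mu^{-1}f_\mu\prod_{\alpha>0}\prod_{0\le k<\langle\alpha,\mu\rangle}\bigl(1-e^{-\alpha}q^{\langle\alpha,\mu\rangle-2k}\bigr),
\]
with $f_\mu$ evaluated on $T\times h_\mu(\C^\times)$ and a sign depending only on $\mu$. By Lemma~\ref{Lem:KP},
\begin{equation}\label{Eq:triangular}
c_\lambda(\Pp_{\lambda,M})=\ch M,\qquad c_\mu(\Pp_{\lambda,M})=0\ \text{ unless }\mu\le\lambda .
\end{equation}

\section{Hyperk\"ahler geometry of the slices}

\subsection{ADHM data}
Choose a faithful representation $N'$ and put $W=N\oplus N'$. Choose bases of weight vectors in both summands such that $G$ is stable under transposition and Hermitian conjugation, and put $K=G\cap U(W)$. Every graded space below is the sum of an $N$-part and an $N'$-part, and all maps respect this decomposition. Let $W_\mu$ be $W$ graded by $\mu$.

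An \emph{ADHM datum} on a graded Hermitian space $V$ is a quadruple $x=(B_1,B_2,i,j)$ with $[B_1,B_2]+ij=0$. Here $B_1,B_2\in\mathrm{End}(V)$ have degrees $1,-1$, and $i\colon W_\mu\to V$, $j\colon V\to W_\mu$ have degree $0$. Its monad on $\C^2\subset\PP^2$ is
\[
V\xrightarrow{\ \sigma_z\ }V\oplus V\oplus W\xrightarrow{\ \tau_z\ }V,\qquad
\sigma_z=\begin{pmatrix}B_1-z_1\\B_2-z_2\\j\end{pmatrix},\quad
\tau_z=(z_2-B_2,\ B_1-z_1,\ i).
\]
Put $\sigma=\sigma_0$, $\tau=\tau_0$, $D_\sigma=\sigma^\dagger\sigma$ and $D_\tau=\tau\tau^\dagger$. The datum is \emph{regular} if $D_\sigma$ and $D_\tau$ are invertible. It is \emph{balanced} if $D_\sigma=D_\tau$, and then we write $D$ for this operator.

We use the following two theorems. They are stated for ungraded data; graded data correspond to equivariant objects.

\begin{Thm}\label{Thm:ADHM}
(1) (Drinfeld, see \cite[Theorem 5.7]{BFG06}.) The monad identifies the stack of ADHM data modulo $GL(V)$ with the stack of families of framed perverse sheaves on $\PP^2$ with $c_2=\dim V$. These are complexes trivialized on the line at infinity whose fibers have torsion free $\Hh^0$, finite length $\Hh^1$, and no other cohomology. Regular data correspond to vector bundles.

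(2) (Donaldson \cite{Don84}.) Each orbit of regular data contains a balanced datum, unique up to the unitary group. The bundle $\ker\tau_z\cap\ker\sigma_z^\dagger$ is then an instanton on $\R^4$. Passing to the underlying holomorphic bundle is a bijection from framed instantons to framed vector bundles on $\PP^2$.
\end{Thm}

We recall the relation with slices, following \cite{BF10,Hen15,MV19}. As $B_1,B_2$ are nilpotent, the monad is a vector bundle away from $0$. It is trivialized over $z_1\ne0$ by $w\mapsto(0,(z_1-B_1)^{-1}iw,w)$, and similarly over $z_2\neq0$. The transition function is
\[
\Theta_x(z)=1-j(z_1-B_1)^{-1}(z_2-B_2)^{-1}i .
\]
The matrix $\varpi(x)=z_1^\mu\Theta_xz_2^\mu$ depends only on $t=z_1z_2$ and lies in the analogue of $\mathcal W_\mu$ for $GL(W)$. We have $\varpi(ax)=a\cdot\varpi(x)$.

Conversely, $\gamma\in\mathcal W_\mu$ defines a framed equivariant bundle $E_\gamma$ on $\PP^2\setminus0$ with transition function $z_1^{-\mu}\gamma z_2^{-\mu}$. This bundle determines $\gamma$, because the trivialization over $z_a\neq0$ is the one that agrees with the framing and is constant along the lines $z_a=\mathrm{const}$. A factorization $\gamma=k_1\gamma'k_2$ with $\gamma'\in\mathcal W_\nu$ and $k_1,k_2\in G[t]$ gives an isomorphism
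\begin{equation}\label{Eq:local iso}
E_\gamma\cong E_{\gamma'}\quad\text{over }\C^2\setminus0,
\end{equation}
by means of $z_1^{-\mu}k_1z_1^\nu$ and $z_2^\nu k_2z_2^{-\mu}$. Taking $\gamma'=t^\lambda$, we see that $E_\gamma$ extends across $0$ for $\gamma\in X_\mu^\reg$. The fibers at $0$ form a bundle $E_0$ on $X^\reg_\mu$, which is $\Vv_{W_\lambda}$, compatibly with scaling.

The corresponding datum lives on the graded space $V=V_\mu^\lambda$ determined by the identity of graded dimensions
\[
\dim_sW_\lambda=\dim_sW_\mu+(s-2+s^{-1})\dim_sV^\lambda_\mu .
\]
Thus $V^\lambda_\mu\cong V^\nu_\mu\oplus V_\nu^\lambda$, and $v_\mu:=\dim V^\lambda_\mu=\frac12\tr_W(\lambda^2-\mu^2)$ is positive for $\mu<\lambda$. Let $\sG_\mu$ be the group of graded automorphisms of $V^\lambda_\mu$ and $\sK_\mu$ its unitary subgroup. Let $\bA_\mu$ be the reduced variety of data on $V^\lambda_\mu$ with $\varpi(x)\in X_\mu$. Its regular part $\bA_\mu^\reg$ is a $\sG_\mu$-torsor over $X_\mu^\reg$.

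For a balanced datum, $\ker D$ splits off as a zero summand, and the complement is regular. So $\varpi$ is a bijection from the balanced data in $\bA_\mu$, modulo $\sK_\mu$, to $X_\mu$. It is proper by homogeneity, hence a homeomorphism. In particular the eigenvalues of $D$ are continuous functions on $X_\mu$, and $\rho=\tr D$ vanishes only at $o$.

\begin{Def}
For a representation $\Pi$ of $L_\lambda\times\sG_\mu$, let $\Vv_\Pi$ be the $L_\mu\times\C^\times$-equivariant bundle on $X_\mu^\reg$ associated with the torsors $\mathcal T$ and $\bA_\mu^\reg$. Here $\C^\times$ acts on $\bA_\mu$ by scaling the data.
\end{Def}

\subsection{Metrics}
The space of all quadruples is quaternionic, with $I=\sqrt{-1}$ and $J\colon(\sigma,\tau^\dagger)\mapsto(\tau^\dagger,-\sigma)$. The regular balanced data modulo $\sK_\mu$ form its hyperk\"ahler quotient. The unit quaternions act on this quotient and permute the complex structures transitively.

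\begin{Lem}\label{Lem:HK}
The variety $X_\mu^\reg$ is a hyperk\"ahler submanifold of this quotient. Each $\Vv_\Pi$ has a $\C^\times$-invariant Hermitian metric whose curvature is of type $(1,1)$ for all the complex structures.
\end{Lem}
\begin{proof}
The group $G$ is the stabilizer of its invariant tensors. Suppose that $\varpi(x)\in G(\Kk)$. In any tensor construction on $W$ the invariants form an orthogonal direct summand, and so give a trivial direct summand of the corresponding framed bundle. By Theorem~\ref{Thm:ADHM}(2) applied to that bundle, the invariant tensors extend to parallel sections. Hence the instanton has holonomy in $K$. Conversely, parallel tensors are holomorphic, so holonomy in $K$ forces $\Theta_x$ to take values in $G$.

The unit quaternions act on instantons by rotations of $\R^4$, so they preserve the locus with holonomy in $K$. Since $\tr_W\nu^2<\tr_W\lambda^2$ for $\nu<\lambda$, the variety $X_\mu^\reg$ is a union of components of that locus. So it is preserved too. Being complex for $I$, it is complex for all the complex structures.

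Parallel transport from infinity gives a $K$-structure on $E_0$, invariant under the circle that defines the grading. This is a reduction of $\mathcal T$ to $K\cap L_\lambda$. The balanced data reduce $\bA_\mu^\reg$ to $\sK_\mu$. These reductions define the metric on $\Vv_\Pi$. Their Chern connections are the natural connections on $E_0=\ker\tau\cap\ker\sigma^\dagger$ and on $V$. These connections are invariant under the unit quaternions, and the claim about curvature follows.
\end{proof}

Let $\Omega$ be the holomorphic symplectic form on $X_\mu^\reg$. It is $L_\mu$-invariant of degree $2$. For a real function $\phi$ put
\[
g_\phi(v)=\tfrac14\sum_{u\in\{1,I,J,IJ\}}\nabla^2\phi(uv,uv),
\]
which is the sum of the values of the Levi form of $\phi$ on $v$ and $Jv$.

\begin{Lem}\label{Lem:potential}
Let $\dot x$ be the horizontal lift of $v$ at a balanced datum, and put $Q(v)=\frac12(\|\dot\sigma D^{-1/2}\|^2+\|D^{-1/2}\dot\tau\|^2)$. Then
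\[
Q\le g_{\log\det D}\le2Q,\qquad|\partial\log\rho|^2\le g_{\log\rho}\le2Q .
\]
\end{Lem}
\begin{proof}
Extend $D$ to all quadruples as $\frac12(D_\sigma+D_\tau)$. We may compute $g_\phi$ in the flat space, on horizontal lifts. Indeed, each moment map $m$ satisfies $\sum_um(u\dot x)=0$, so the terms involving the second fundamental form of the level set cancel.

Horizontality means that $\sigma^\dagger\dot\sigma=\dot\tau\tau^\dagger=:\mathsf a$ and $\tau\dot\sigma=-\dot\tau\sigma=:\mathsf b$. The derivatives of $D$ along the four vectors $u\dot x$ are $\mathsf a+\mathsf a^\dagger$, $\sqrt{-1}(\mathsf a-\mathsf a^\dagger)$, $-(\mathsf b+\mathsf b^\dagger)$ and $\sqrt{-1}(\mathsf b-\mathsf b^\dagger)$. Hence
\begin{align*}
g_{\log\det D}(v)&=2Q(v)-\|D^{-1/2}\mathsf aD^{-1/2}\|^2-\|D^{-1/2}\mathsf bD^{-1/2}\|^2,\\
g_{\log\rho}(v)&=\rho^{-1}(\|\dot\sigma\|^2+\|\dot\tau\|^2)-\rho^{-2}(|\tr\mathsf a|^2+|\tr\mathsf b|^2).
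\end{align*}
The maps $\sigma D^{-1/2}$ and $\tau^\dagger D^{-1/2}$ are isometries with orthogonal images. Apply Bessel's inequality to $\dot\sigma$ and to $\dot\tau^\dagger$, and average. In each line, the subtracted terms then total at most half of the first term. It remains to note that $\partial\rho(v)=\tr\mathsf a$ and $\|\dot\sigma\|^2+\|\dot\tau\|^2\le2\rho Q(v)$.
\end{proof}

We write $g_\mu=g_{\log\det D}$. This is a $\C^\times$-invariant Hermitian metric on $X^\reg_\mu$.

\subsection{Almost balanced data}
Call a regular datum \emph{$C$-balanced} if $C^{-1}D_\sigma\le D_\tau\le CD_\sigma$. For a tangent vector $\dot x$ at a regular datum $x$, put
\[
\|\dot x\|_x=\sup_{u\ne0}\frac{|\dot\sigma u|}{|\sigma u|}+\sup_{u\ne0}\frac{|\dot\tau^\dagger u|}{|\tau^\dagger u|}.
\]
This changes by a bounded factor when $x$ and $\dot x$ are moved by an element of a compact subset of $\sG_\mu$.

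\begin{Lem}\label{Lem:balanced}
The following hold with constants depending only on $C$ and the dimensions.
\begin{enumerate}
\item If $x$ and $\mathsf gx$ are $C$-balanced, where $\mathsf g\in\sG_\mu$, then $\mathsf g^{\pm1}$ is bounded.
\item If $x\in\bA_\mu^\reg$ is $C$-balanced, then $g_\mu(v)^{1/2}\asymp\inf\|\dot x\|_x$, the infimum being over all lifts $\dot x$ of $v$.
\end{enumerate}
\end{Lem}
\begin{proof}
For a graded orthogonal projector $P$ on $V$ put
\begin{align*}
\mathrm{out}(P)&=\textstyle\sum_a\|(1-P)B_aP\|^2+\|jP\|^2,\\
\mathrm{in}(P)&=\textstyle\sum_a\|PB_a(1-P)\|^2+\|Pi\|^2 .
\end{align*}
We claim that for $C$-balanced data
\begin{equation}\label{Eq:Poincare}
\mathrm{out}(P)\asymp\tr(PD_\sigma)\asymp\mathrm{in}(P).
\end{equation}
The upper bounds are clear. Suppose that along a sequence we have $\tr(PD_\sigma)=1$ and $\mathrm{out}(P)\to0$; we may assume that $P$ is fixed. The operators $B_aP$, $PB_a$ and $Pi$ are bounded. So along a subsequence $PB_aP$ converges to a nilpotent operator $b_a$, and
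\[
[b_1,b_2]=0,\qquad\textstyle\sum\|b_a\|^2=1,\qquad\sum b_ab_a^\dagger\le C\sum b_a^\dagger b_a .
\]
The nonzero invariant subspace $\mathrm{im}\,b_1+\mathrm{im}\,b_2$ contains a nonzero vector killed by $b_1$ and $b_2$. By the last inequality this vector is orthogonal to both images, which is absurd. The bound for $\mathrm{in}(P)$ follows by taking adjoints.

(1) We may assume that $\mathsf g=e^\psi$ with $\psi$ Hermitian. Extend $\psi$ by zero on $W$. Consider a gap of length $\ell$ between consecutive nonnegative eigenvalues, and let $P$ project onto the eigenvalues above it. Passing from $x$ to $\mathsf gx$ multiplies $\mathrm{in}(P)/\mathrm{out}(P)$ by at least $e^{4\ell}$. So $\ell$ is bounded by \eqref{Eq:Poincare}. The negative eigenvalues are treated in the same way.

(2) By (1) we may assume that $x$ is balanced. By Lemma~\ref{Lem:potential}, it suffices to show that horizontal projection is bounded for $\|\cdot\|_x$. Up to the sign of $\psi$, the projection subtracts from $\dot x$ the infinitesimal gauge transformation $[\psi,x]$, where
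\[
\Delta\psi:=D\psi+\psi D-\textstyle\sum_a(B_a^\dagger\psi B_a+B_a\psi B_a^\dagger)=\sigma^\dagger\dot\sigma-\dot\tau\tau^\dagger .
\]
Put $R=D^{1/2}$ and $A=\|R^{-1}(\Delta\psi)R^{-1}\|$, so that $A\lesssim\|\dot x\|_x$. As $\Delta$ commutes with $\dagger$, in estimating $\psi$ by $A$ we may assume that $\psi$ is Hermitian. For $P$ and $\ell$ as in (1),
\[
A\tr(PD)\ge\tr(P\Delta\psi)=\langle[\psi,x],[P,x]\rangle\ge\ell\,(\mathrm{in}(P)+\mathrm{out}(P)).
\]
So $\ell\lesssim A$ by \eqref{Eq:Poincare}. Arguing likewise for negative eigenvalues, we get $\|\psi\|\lesssim A$. The formula for $\Delta$ now gives $\|R\psi R^{-1}+R^{-1}\psi R\|\lesssim A$. In an eigenbasis of $R$ this bounds both summands. Finally,
$\|[\psi,x]\|_x\lesssim\|\psi\|+\|R\psi R^{-1}\|+\|R^{-1}\psi R\|\lesssim A$.
\end{proof}

\subsection{Comparison of the slices}

\begin{Prop}\label{Prop:chart}
Let $(\Gamma,e,p)$ be a chart of type $\nu$ on $X_\mu$, and let $b\in p^{-1}(o)$. Choose functions $w$ such that $(w,p)\colon\Gamma\to\C^{d_\nu-d_\mu}\times X_\nu$ is \'etale at $b$. The following hold on the regular part of a neighborhood of $b$.
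\begin{enumerate}
\item The ordered eigenvalues of $e^*D$ are comparable to those of $1\oplus p^*D$.
\item $e^*g_\mu\asymp|dw|^2+p^*g_\nu$.
\item There is an algebraic isomorphism $e^*\Vv_\Pi\cong p^*\Vv_{\Pi'}$ which is bounded and has bounded inverse. Here $\Pi'$ is the restriction of $\Pi$ to $L_\lambda\times\sG_\nu$.
\end{enumerate}
\end{Prop}
\begin{proof}
Write $V^\lambda_\mu=V''\oplus V'$ with $V'=V^\lambda_\nu$. Let $x_0$ be a regular balanced datum on $V''$ with $\varpi(x_0)=e(b)$. The varieties
\[
\bS_\mu=\Gamma\times_{X_\mu}\bA_\mu,\qquad\bS_\nu=\Gamma\times_{X_\nu}\bA_\nu
\]
have $\sG_\nu$-fixed base points $(b,x_0\oplus0)$ and $(b,0)$.

\emph{Step 1: gluing.} Over $\bS_\nu$, use \eqref{Eq:local iso} to glue the universal monad on $\C^2$ to the family $E_e$ on $\PP^2\setminus0$. We obtain a $\sG_\nu$-equivariant family of framed perverse sheaves. At the base point it is the sum of the vector bundle extending $E_{e(b)}$ and the complex $V'\otimes\Oo_0[-1]$. By Theorem~\ref{Thm:ADHM}(1), the family comes from a datum on an equivariant graded vector bundle. As $\sG_\nu$ is reductive, this bundle is equivariantly trivial near the base point, with fiber $V''\oplus V'$.

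So, near the base point, we get an equivariant map $\bS_\nu\to\bS_\mu$ over $\Gamma$. Gluing the other universal monad to $E_p$ gives in the same way a map $\bS_\mu\to\bS_\nu$. Both maps preserve the base points. Let $f$ be either of them. The families of monads of $s$ and of $f(s)$ are quasi-isomorphic over $\C^2$.

Denote by $x\in\bA_\mu$ and $x'\in\bA_\nu$ the data underlying $s$ and $f(s)$, in the appropriate order. Over a local ring, quasi-isomorphic bounded complexes of free modules differ by contractible summands. Hence the maximal minors of $\sigma_x$ and of $\sigma_{x'}$ generate the same ideal, and likewise for $\tau$. Therefore
\begin{equation}\label{Eq:det}
\det D_\sigma(x)\asymp\det D_\sigma(x'),\qquad\det D_\tau(x)\asymp\det D_\tau(x').
\end{equation}

\emph{Step 2: an estimate from equivariance.} Locally, $\bS_\mu$ and $\bS_\nu$ embed in vector spaces with coordinates $x$ and $(w,x')$. Extend $f$ holomorphically to these spaces and average over $\sK_\nu$. Let $u\in V'$ be a homogeneous unit vector, and let a circle act by $\zeta$ on $u$ and trivially on $u^\perp$.

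The function $s\mapsto\sigma_{f(s)}u$ has weight $-1$, because $B_au\perp u$ for reasons of degree. On the linear subspace $\sigma_su=0$, all coordinates have weight $\ge0$. So the function vanishes on this subspace. Since $f$ has bounded first and second derivatives, we obtain, uniformly in $u$,
\begin{equation}\label{Eq:Schwarz}
|\sigma_{f(s)}u|\lesssim|\sigma_su|,\qquad
|\sigma_{df(\dot s)}u|\lesssim|\sigma_{\dot s}u|+|\dot s|\,|\sigma_su| .
\end{equation}
The same holds with $\tau^\dagger$ in place of $\sigma$.

\emph{Step 3: conclusion.} A regular point of $\Gamma$ near $b$ has lifts of the following two kinds, close to the base points:
\begin{enumerate}
\item[(i)] $s\in\bS_\nu$, with $x'$ balanced;
\item[(ii)] $s\in\bS_\mu$, with $x$ balanced and $D(x)$ preserving $V''$ and $V'$.
\end{enumerate}
By \eqref{Eq:Schwarz}, $D_\sigma(x)\lesssim1\oplus D(x')$ in case (i), and $D_\sigma(x')\lesssim D(x)|_{V'}$ in case (ii). The same holds for $D_\tau$. By \eqref{Eq:det} these inequalities can be reversed, so in both cases
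\[
D_\sigma(x)\asymp D_\tau(x)\asymp1\oplus D_\sigma(x')\asymp1\oplus D_\tau(x').
\]
Thus $x$ and $x'$ are $C$-balanced for a fixed $C$. By Lemma~\ref{Lem:balanced}(1), bounded gauge transformations make them balanced. This proves (1).

The second inequality in \eqref{Eq:Schwarz} now gives $\|\dot x\|_x\lesssim|\dot w|+\|\dot x'\|_{x'}$ in case (i), and the opposite inequality in case (ii). With Lemma~\ref{Lem:balanced}(2), this proves (2).

The map $\bS_\nu\to\bS_\mu$ identifies $e^*\bA_\mu^\reg$ with the torsor induced from $p^*\bA_\nu^\reg$. It keeps the unitary reductions at bounded distance, as we just saw. The chart identifies $e^*\mathcal T$ with $p^*\mathcal T$. On $E_0=\ker\tau/\mathrm{im}\,\sigma$ this identification and its inverse are induced by chain maps that are regular at the base point, so they are bounded. Hence the two reductions of $\mathcal T$ are also at bounded distance, and (3) follows.
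\end{proof}

\subsection{A resolution of the slices}

\begin{Prop}\label{Prop:resolution}
There are smooth Deligne--Mumford stacks $\wt X_\mu$ and proper $\C^\times$-equivariant maps $\pi\colon\wt X_\mu\to X_\mu$ with the following properties. The map $\pi$ is an isomorphism over $X_\mu^\reg$, and the complement is a normal crossing divisor $\bigcup_{\mu\le\nu<\lambda}\Sigma_\nu$.
\begin{enumerate}
\item For every chart, the pull-backs of $\wt X_\mu$ and $\wt X_\nu$ to $\Gamma$ agree, together with their divisors.
\item Let $\mu<\lambda$ and $\wt X^\circ_\mu=\pi^{-1}(X^\circ_\mu)$. Then $\wt X_\mu=[(\wt X_\mu^\circ\times\mathbb A^1)/\C^\times]$, with $\pi(\tilde x,u)=u\cdot\pi(\tilde x)$. The divisor $\Sigma_\mu$ is $\{u=0\}$, and the other divisors come from $\wt X^\circ_\mu$.
\item In local coordinates $(u_\nu,w)$ in which $\Sigma_\nu=\{u_\nu=0\}$,
\[
g_\mu\asymp\sum\Bigl|\frac{du_\nu}{u_\nu}\Bigr|^2+|dw|^2,\quad
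\det D\asymp\prod|u_\nu|^{2v_\nu},\quad
|\Omega^{n_\mu}|_{g_\mu}\asymp\prod|u_\nu|^{2n_\nu}.
\]
\item The sections of $\Vv_\Pi$ of locally bounded norm form a vector bundle $\wt\Vv_\Pi$ on $\wt X_\mu$, on which the norm is comparable to a smooth one. In the presentation (2) it is pulled back from $\wt X_\mu^\circ$.
\end{enumerate}
\end{Prop}
\begin{proof}
Near $S_\nu$, let $\mathcal I_\nu^k$ be the ideal whose pull-back to a chart of type $\nu$ is generated by the functions of degree $\ge k$ on $X_\nu$. It consists of the functions that are locally $O((p^*\rho)^{k/2})$. By Proposition~\ref{Prop:chart}(1), $p^*\rho$ is comparable to the $(v_\mu-v_\nu+1)$-st largest eigenvalue of $D$. So $\mathcal I_\nu^k$ does not depend on the chart. Composing charts, we see that these ideals correspond to each other under all charts.

Order the $\nu<\lambda$ totally, refining $\le$, and treat them in increasing order. At the step $\nu$, the stack obtained so far contains the complement in $X_\mu$ of the earlier strata as a dense open subset, and $S_\nu$ is closed in this subset. Extend $\mathcal I_\nu^k$ to the largest ideal with this restriction, and take the stack-theoretic $\mathrm{Proj}$ of $\bigoplus_k\mathcal I^k_\nu$, as in \cite{ATW24}. These operations commute with smooth base change, which gives (1).

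The first step on $X_\mu$ is the weighted blow-up $[(X_\mu^\circ\times\mathbb A^1)/\C^\times]$ of the vertex. The remaining ideals are $\C^\times$-invariant, so the later steps are pulled back from $X_\mu^\circ$. This gives (2). By descending induction on $\mu$, starting from the point $X_\lambda$, all the graded algebras above are finitely generated, and $\wt X_\mu$ is smooth with normal crossings.

We prove (3) and (4) by the same induction. Over $X_\mu^\circ$ they follow from (1) and Proposition~\ref{Prop:chart}. Here we use that $e^*\Omega^{n_\mu}/(dw\wedge p^*\Omega^{n_\nu})$ is a unit, being invertible outside codimension two on a normal variety. Along $\Sigma_\mu$ they follow from (2) and homogeneity: $g_\mu$ and the norm on $\Vv_\Pi$ are invariant, while $\det D$ and $\Omega^{n_\mu}$ have degrees $2v_\mu$ and $2n_\mu$.
\end{proof}

\section{Purity and canonical bases}

\subsection{Main result}

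\begin{Thm}\label{Thm:main}
Let $G$ and $N$ be arbitrary. The class $[\Pp_{\lambda,M}]$ is the unique element $\xi\in\Aa$ with the following properties:
\begin{enumerate}
\item $c_\lambda(\xi)=\ch M$;
\item for every $\mu\ne\lambda$, the function $c_\mu(\xi)$ vanishes at $q=0$ and at $q=\infty$.
\end{enumerate}
\end{Thm}

\begin{Rem}
The theorem computes the basis. Start with any $\xi$ supported over $\overline{\Gr}{}^\lambda$ with $c_\lambda(\xi)=\ch M$, and go through the $\mu<\lambda$ in decreasing order. At each step, $c_\mu(\xi)$ is uniquely the sum of a Laurent polynomial and a function vanishing at $0$ and $\infty$. Subtract from $\xi$ any class supported over $\overline{\Gr}{}^\mu$ whose $c_\mu$ is this polynomial. For example, let $G=SL_2$, $N=0$, $\lambda=\alpha^\vee$, and let $M$ be trivial. Then $X_0$ is the nilpotent cone and
\[
c_0(\Pp_{\lambda,M})=\frac{-q(1+q^2)}{(1-q^2e^\alpha)(1-q^2e^{-\alpha})}.
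\]
\end{Rem}

\begin{Thm}\label{Thm:Ext}
Let $N=0$, and let $\Pp,\Pp'$ be two of the sheaves $\Pp_{\nu,M}$. Compute $\Ext$ in the $G(\Oo)$-equivariant derived category of any Schubert variety containing their supports. Then $\Ext^i(\Pp,\Pp')$ lives in degrees $\le-i$ for the loop rotation, and
\[
\sum_i(-1)^i\ch\Ext^i(\Pp,\Pp')\in\delta_{\Pp,\Pp'}+q^{-1}\Z[\![q^{-1}]\!].
\]
\end{Thm}

Both theorems will be deduced in Section~\ref{Ssec:proofs} from the following local statement.

\begin{Thm}[Purity]\label{Thm:purity}
For every representation $\Pi$ of $L_\lambda\times\sG_\mu$, the IC-extension $F_\Pi$ of $\Vv_\Pi$ exists. The space $H^j(X_\mu,F_\Pi)$ lives in degrees $\ge-j$, and $H^j_o(X_\mu,F_\Pi)$ lives in degrees $\le-j$.
\end{Thm}

\subsection{A vanishing theorem}
Fix $\mu<\lambda$ and $\Pi$. We drop these indices and write $n=n_\mu$, $v=v_\mu$. Define vector bundles on $\wt X$ by
\[
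\Ee^+=\wt\Vv\Bigl(\sum_\nu(n_\nu-1)\Sigma_\nu\Bigr),\qquad\Ee^-=\wt\Vv\Bigl(\sum_\nu n_\nu\Sigma_\nu\Bigr).
\]
A subscript $k$ on a cohomology group denotes the part of degree $k$.

\begin{Prop}\label{Prop:vanishing}
We have $H^j(\wt X^\circ,\Ee^+)_k=0$ for $j\ge n$ and $k\ge-j$, and $H^j(\wt X^\circ,\Ee^-)_k=0$ for $j<n$ and $k<-j$.
\end{Prop}
\begin{proof}
\emph{Step 1: reduction to a compact orbifold.} Put $Y=\wt X^\circ/2^{\Z}$. It is a principal bundle for the elliptic curve $\C^\times/2^\Z$ over the proper stack $[\wt X^\circ/\C^\times]$. Let $\Ee_k^\pm$ be the bundle on $Y$ whose sections are the sections of $\Ee^\pm$ that are homogeneous of degree $k$ under $2^\Z$. The covering $\wt X^\circ\to Y$ defines a class in $H^1(Y,\Oo)$ which generates $H^1(\Oo)$ of each fiber. By Leray--Hirsch and GAGA,
\[
H^j(Y,\Ee_k^\pm)\cong H^j(\wt X^\circ,\Ee^\pm)_k\oplus H^{j-1}(\wt X^\circ,\Ee^\pm)_k .
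\]
So it suffices to prove that
\begin{equation}\label{Eq:Hopf}
H^j(Y,\Ee^\pm_k)=0\quad\text{if }(j-n)(j+k)>0,\text{ where $\pm$ is the sign of }j-n .
\end{equation}

\emph{Step 2: the Bochner identity.} For $\epsilon>0$ put $\phi=\log\rho+\epsilon\log\det D$ and $g=g_\phi$. By Lemma~\ref{Lem:potential}, $g\asymp g_\mu$ and $|\db\log\rho|_g\le1$.

Let $\nabla$ combine the hyperk\"ahler Levi-Civita connection with the Chern connection of $\Vv$. Let $(\bar e_a)$ be a frame of $T^{0,1}$ and $(\bar e^a)$ the dual frame. On $\Vv$-valued $(0,*)$-forms we have the operators
\[
\db=\textstyle\sum\bar e^a\wedge\nabla_{\bar e_a},\qquad\delta=\sum\bar e^a\wedge\nabla_{J\bar e_a}.
\]
For $\zeta\in\C$, the operator $\db+\zeta\delta$ is conjugate to the Dolbeault operator of another of the complex structures. Its square vanishes by Lemma~\ref{Lem:HK}, so $\db^2=\delta^2=\{\db,\delta\}=0$.

The $(0,2)$-form $\omega=\delta\db\phi$ is killed by $\db$ and $\delta$. It satisfies $\omega(\bar u,Ju)=g(u)$ for $u$ of type $(1,0)$. Let $L=\omega\wedge$, and let $\Lambda$ be its adjoint for $g$. Then $[L,\Lambda]=j-n$ on $(0,j)$-forms. For $s\in\R$ put $\delta_s=\delta-s\,\delta\phi\wedge$, so that $\{\db,\delta_s\}=sL$.

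Let $dm=|\Omega^n|_g\,\mathrm{vol}_g$, which is a constant multiple of $\omega^n\wedge\Omega^n$. For the metric $g$ and the measure $e^{-s\phi}dm$ we have Verbitsky's Kodaira identities \cite{Ver02,Ver07}
\begin{equation}\label{Eq:Kodaira}
\db^*=[\delta_s,\Lambda],\qquad\delta_s^*=[\Lambda,\db].
\end{equation}
We recall the reason. Let $*$ be the symplectic star operator of $\omega$ on $(0,*)$-forms. Let $c$ be the antilinear map to $\Vv^*$-valued $(0,*)$-forms given by complex conjugation, $J$, and the metric of $\Vv$ multiplied by $e^{-s\phi}$. Up to signs, $c$ exchanges $\db$ and $\delta_s$, and the inner product is a constant multiple of $\int\alpha\wedge*c\alpha'\wedge\Omega^n$. Since $\Omega$ is parallel, Stokes' formula holds for both operators. Hence $\db^*=\pm*\delta_s*$ and $\delta_s^*=\pm*\db*$. For an operator $d\in\{\db,\delta_s\}$, which commutes with $L$, Weil's formula for $*$ on the Lefschetz components gives $*d*=\pm[\Lambda,d]$. This is the calculation in the usual proof of the K\"ahler identities \cite[Proposition 3.1.12]{Huy05}. The signs are read off from the symbols in flat space.

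From \eqref{Eq:Kodaira} we get, on $(0,j)$-forms,
\begin{equation}\label{Eq:Bochner}
\{\db,\db^*\}-\{\delta_s,\delta_s^*\}=[\{\db,\delta_s\},\Lambda]=s(j-n).
\end{equation}

\emph{Step 3: the estimate.} Let $j,k$ be as in \eqref{Eq:Hopf}, and put
\[
m=j-n,\qquad\kappa=k+n,\qquad s=\kappa+2m .
\]
The hypothesis says that $sm>m^2$. In particular $s$ has the sign of $m$.

Real scalings preserve $g$, $\db$ and $\delta$, and $dm$ is homogeneous of degree $2n$. So forms that are homogeneous of degree $k$ under $2^\Z$ have an $L^2$-norm on $X^\reg/2^\Z$ with respect to the measure
\[
dm'=\rho^{-\kappa}(\det D/\rho^v)^{-s\epsilon}\,dm .
\]
Put $\beta=s(1+\epsilon v)-\kappa$. Multiplication by $\rho^{\beta/2}$ is an isometry onto the forms of degree $k+\beta$ with the measure $e^{-s\phi}dm$. It conjugates $\db$ into $\db-\frac\beta2\db\log\rho\wedge$. So it changes $\db+\db^*$ by an operator of norm at most $|\beta|/2$. By \eqref{Eq:Bochner}, every smooth $(0,j)$-form $\alpha$ of degree $k$ with compact support in $X^\reg/2^\Z$ satisfies
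\[
\|(\db+\db^*)\alpha\|\ge\bigl(\sqrt{sm}-|\beta|/2\bigr)\|\alpha\| .
\]
As $\epsilon\to0$ we have $|\beta|/2\to|m|<\sqrt{sm}$. Fix $\epsilon$ so small that the constant is positive and $|s|\epsilon v<1$.

The metric $g$ is complete on $X^\reg/2^\Z$ by Proposition~\ref{Prop:resolution}(3). So compactly supported forms are dense in the graph norm. It follows that the $L^2$-Dolbeault cohomology for $g$ and $dm'$ vanishes in degree $j$.

\emph{Step 4: identification of the $L^2$-cohomology.} By Proposition~\ref{Prop:resolution}, in an orbifold chart of $Y$ the metric $g$ is comparable to a product of cylindrical and Euclidean metrics, and
\[
dm'\asymp\prod|u_\nu|^{2\theta_\nu}\,\mathrm{vol}_g,\qquad\theta_\nu=n_\nu-s\epsilon v_\nu\notin\Z .
\]
Consider the punctured disc with metric $|du/u|^2$ and weight $|u|^{2\theta}$, where $\theta\notin\Z$. On the $l$-th Fourier mode, $\bar u\partial_{\bar u}$ acts as $\frac12(\partial_r-l)$ with $r=\log|u|$. As $|l+\theta|$ is bounded away from zero, $\db$ is surjective on $L^2$. Its kernel consists of the holomorphic functions of order $>-\theta$. On an ordinary disc $\db$ is also surjective on $L^2$.

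Apply the bounded solution operators orthogonal to the kernels, one variable at a time, and average over the finite group of the chart. We find that the forms $\alpha$ with $\alpha$ and $\db\alpha$ locally $L^2$ on $Y$ give a fine resolution of the sheaf of sections of $\wt\Vv$ having order $>-\theta_\nu$ along each $\Sigma_\nu$. This sheaf is $\Ee_k^+$ if $s>0$, and $\Ee_k^-$ if $s<0$. So Step 3 proves \eqref{Eq:Hopf}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:purity}]
The case $\mu=\lambda$ is trivial. By descending induction on $\mu$, and for all $\Pi$ at once, we prove in addition that both $R\pi_*\Ee^+$ and $R\pi_*\Ee^-$ are IC-extensions of $\Vv$.

By Propositions~\ref{Prop:chart}(3) and~\ref{Prop:resolution}(1), flat base change and induction, both complexes satisfy the conditions of Definition~\ref{Def:IC} along $S_\nu$ for $\nu>\mu$. By uniqueness, they have the same restriction $F^\circ$ to $X^\circ$. Proposition~\ref{Prop:vanishing} now says that
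\begin{equation}\label{Eq:gap}
H^j(X^\circ,F^\circ)\text{ lives in degrees }
\begin{cases}\ge-j>-n&\text{if }j<n,\\\le-j-1<-n&\text{if }j\ge n.\end{cases}
\end{equation}
By Proposition~\ref{Prop:resolution}(2) and (4), restriction identifies $R\Gamma(\wt X,\Ee^+)$ with the part of $R\Gamma(X^\circ,F^\circ)$ of degree $>-n$. It identifies $R\Gamma(\wt X,\Ee^-)$ with the part of degree $\ge-n$. By \eqref{Eq:gap}, both parts equal $\tau_{<n}R\Gamma(X^\circ,F^\circ)$.

Since $X$ is affine, both complexes therefore satisfy the conditions at $o$. For $F=R\pi_*\Ee^\pm$ we have $H^j(X,F)=H^j(X^\circ,F^\circ)$ for $j<n$, and $H^j_o(X,F)=H^{j-1}(X^\circ,F^\circ)$ for $j>n$. All other groups vanish. The bounds follow from \eqref{Eq:gap}.
\end{proof}

\subsection{Proofs of the main theorems}\label{Ssec:proofs}
Let $V_0$ be the component of the $N$-part of $V^\lambda_\mu$ in grading $0$. Put $\Qq_\mu=N[t]\cap t^{\mu}t^{-1}N[t^{-1}]$. It is spanned by the vectors $t^kw$ with $w$ of weight $\beta$ and $0\le k<\langle\beta,\mu\rangle$, and $t^kw$ has degree $2k-\langle\beta,\mu\rangle$.

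\begin{Lem}\label{Lem:Q}
There is an $L_\mu\times\C^\times$-equivariant isomorphism of bundles on $X_\mu^\reg$
\[
q\Qq\cong(q\Qq_\mu\otimes\Oo)\oplus\Vv_{V_0}.
\]
\end{Lem}
\begin{proof}
Let $\gamma=\varpi(x)$, and consider only $N$-parts. The sections of $E_\gamma$ over $z_1\ne0$ form the space $N[z_1^{\pm1},z_2]$. Multiplication by $z_1^{-\mu}$ identifies $N[t]$ with its equivariant sections. It identifies $N[t]\cap\gamma N[t]$ with those that extend to $\C^2$. Define
\[
\varepsilon\Bigl(\sum z_1^az_2^bw_{ab}\Bigr)=\sum_{a\ge0}B_2^bB_1^a\,i\,w_{ab}.
\]
This map is onto $V$, because $V$ is generated by the image of $i$, and $[B_1,B_2]$ takes values in that image.

A section over $\C^2$ has a unique representative $(u_1,u_2,w)\in\ker\tau_z$ with $u_1\in V[z_2]$. In our trivialization it equals $w+j(z_1-B_1)^{-1}u_1$, which has polynomial part $w$. Given $w$, the equation $\tau_z(u_1,u_2,w)=0$ has at most one such solution, and it has one exactly when $\varepsilon(w)=0$. Hence $\ker\varepsilon=\Gamma(\C^2,E_\gamma)\oplus z_1^{-1}N[z_1^{-1},z_2]$.

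Taking equivariant sections, we get an exact sequence $0\to\Qq_\mu\otimes\Oo\to\Qq\to\Vv_{V_0}\to0$, whose last map raises the degree by one. Since $\gamma\in t^\mu G_1$, the space $t^\mu t^{-1}N[t^{-1}]$ is a complement to $\gamma N(\Oo)$ in $N(\Kk)$. Projecting to this complement, and then to $\Qq_\mu$, splits the sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
We have $\mathsf e_\mu=\sum_b(-y)^b\ch\Lambda^b(q\Qq_\mu)^*$. So Lemmas~\ref{Lem:KP} and~\ref{Lem:Q}, together with \eqref{Eq:restriction}, give
\begin{equation}\label{Eq:formula}
c_\mu(\Pp_{\lambda,M})=(-q)^{n_\mu}\sum_b(-y)^b\,\chi\bigl(F_{M\otimes\Lambda^bV_0^*}\bigr)\qquad(\mu\le\lambda).
\end{equation}
Let $\mu<\lambda$. Then $H^j(F_\Pi)$ vanishes for $j\ge n_\mu$, and $H^j_o(F_\Pi)$ vanishes for $j\le n_\mu$. By Theorem~\ref{Thm:purity}, the expansion of \eqref{Eq:formula} at $q=0$ has only positive powers of $q$, and its expansion at $q=\infty$ has only negative powers. With \eqref{Eq:triangular}, this proves (1) and (2).

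Suppose that two solutions have a nonzero difference $\xi$. Expand $\xi$ in the basis, and choose $\mu$ maximal among the coweights that occur. By \eqref{Eq:triangular}, $c_\mu(\xi)$ is a nonzero Laurent polynomial in $q^{1/2}$. It cannot vanish at both $0$ and $\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Ext}]
Filter $R\mathrm{Hom}(\Pp,\Pp')$ by local cohomology along the orbits. The piece for $\Gr^\mu$ is the equivariant cohomology of $\mathcal C=R\Gamma_{\Gr^\mu}R\mathcal Hom(\Pp,\Pp')$.

Put $A=q^{-d_\mu/2}\Pp|_{X_\mu}[-d_\mu/2]$, and define $A'$ similarly from $\Pp'$. By \eqref{Eq:restriction} and Theorem~\ref{Thm:purity}, $H^a(A)$ lives in degrees $\ge-a$, and $H^b_o(A')$ lives in degrees $\le-b$. The $r$-th term of a minimal free resolution of $H^a(A)$ over $\C[X_\mu]$ is generated in degrees $\ge r-a$. So $\Ext^r_{\C[X_\mu]}(H^a(A),H^b_o(A'))$ lives in degrees $\le-(r+b-a)$. Hence the restriction of $\Hh^l(\mathcal C)$ to the slice lives in degrees $\le-l$.

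The sheaf $\Hh^l(\mathcal C)$ has an exhaustive filtration whose quotients are equivariant vector bundles on $\Gr^\mu$. The $r$-th equivariant cohomology of such a bundle with fiber $E$ is $H^r(\mathfrak u_\mu,E)^{L_\mu}$. As $\mathfrak u_\mu$ lives in degrees $\ge1$, this lowers degrees by at least $r$. On $L_\mu$-invariants the gradings by $h_\mu$ and by loop rotation agree. This proves the bound.

The same description shows that the degrees are integers, and that each degree occurs with finite multiplicity. Negative $\Ext$ groups vanish, and $\Ext^0$ is given by Schur's lemma. The last assertion follows.
\end{proof}

\subsection{The bar involution}
In this last subsection we restate Theorem~\ref{Thm:main} in the form that is usual for canonical bases. A bar denotes the substitution $q^{1/2}\mapsto q^{-1/2}$, with $y$ and $T$ fixed.

\begin{Cor}\label{Cor:bar}
There is a unique involution $\iota$ of $\Aa$ such that $c_\mu(\iota\xi)=\overline{c_\mu(\xi)}$ for all $\mu$. The class $[\Pp_{\lambda,M}]$ is the unique $\xi\in\Aa$ such that
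\begin{enumerate}
\item $\iota\xi=\xi$;
\item $c_\mu(\xi)-\delta_{\lambda\mu}\ch M$ vanishes at $q=\infty$ for all $\mu$.
\end{enumerate}
\end{Cor}
\begin{proof}
We first show that $q^{n}\chi(F_\Pi)$ is bar invariant, where $n=n_\mu$. Write $\chi_\Pi(z,q)$ for the value of $\chi(F_\Pi)$ at $z\in T$.

By local duality on the slices $X_\nu$, the conditions of Definition~\ref{Def:IC} are self-dual. The form $\Omega^n$ is $T$-invariant of degree $2n$. So the Grothendieck--Serre dual of $F_\Pi$ is $q^{2n}F_{\Pi^*}[2n]$, and
\[
\chi_\Pi(z^{-1},q^{-1})=q^{2n}\chi_{\Pi^*}(z,q).
\]
Transposition of matrices is an automorphism of $X_\mu$ which commutes with scaling and inverts the action of $T$. It lifts to $\mathcal T$, by transposing a factorization $\gamma=k_1t^\lambda k_2$. It lifts to $\bA_\mu$ by $x\mapsto(B_2^{\mathsf T},B_1^{\mathsf T},j^{\mathsf T},i^{\mathsf T})$. Both lifts twist the structure group by the inverse transpose, so $\Vv_\Pi$ is carried to $\Vv_{\Pi^*}$. Hence $\chi_{\Pi^*}(z,q)=\chi_\Pi(z^{-1},q)$, which proves the claim.

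By \eqref{Eq:formula}, all $c_\mu(\Pp_{\lambda,M})$ are bar invariant. So the antilinear involution that fixes the basis has the required property. It is unique because the $c_\mu$ separate the elements of $\Aa$, by \eqref{Eq:triangular}. The difference of two solutions of (1) and (2) has all its local characters vanishing at $0$ and $\infty$. It is therefore zero, as in the proof of Theorem~\ref{Thm:main}.
\end{proof}

For $G=GL_n$ and $N=0$, the involution $\iota$ is the one used in \cite{CW19,FF21}, since both are antilinear and fix the simple classes. For arbitrary $G$, Corollary~\ref{Cor:bar} is the algebraic characterization asked for in \cite{FF21}.

\end{document}
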